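\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\II}{{\mathbf I}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Small doubling in arbitrary groups]
{Small doubling in arbitrary groups:\\ an inverse theorem with exponent $5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Keywords}: small doubling, approximate groups, non-abelian
Freiman theorem, nilpotent groups, entropy}
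\thanks{{\it Mathematics Subject Classification} 2020: Primary 11P70;
Secondary 11B30, 20F18, 20F69, 94A17.}

\maketitle

\section{Introduction}

This paper has three purposes:

\noindent
a) To find many almost periods for a set of small doubling in any group.

\noindent
b) To attach matrices to these almost periods, and to show that many of the
matrices are close to the identity.

\noindent
c) To deduce a new bound in the inverse problem for sets of small doubling,
with no assumption on the group or on the doubling constant.

\medskip

We describe (c) first, since (a) and (b) serve it. Freiman, Herzog,
Longobardi, Maj and Stanchescu \cite{FHLMS} described the non-abelian subsets
$S$ of the monoid $BS^+(1,2)$ with $|S^2|<3.5|S|-4$, and proposed the study of
such {\it extended inverse problems} in other groups. The widest form of their
question is the following.

{\bf Q.} What is the structure of a finite subset $S$ of an {\bf arbitrary}
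group if $|S^2|\le K|S|$, and how does it depend on $K$?

The question reduces to {\it $K$-approximate groups}. These are the finite sets
$A=A^{-1}\ni1$ for which $A^2$ is covered by $K$ left translates of $A$. We
always take $K\ge2$. Building on work of Hrushovski \cite{Hr}, Breuillard, Green
and Tao \cite{BGT} proved that $A$ is covered by $O_K(1)$ cosets of a
finite-by-nilpotent group whose finite part lies in $A^4$. Their proof gives no
bound for the number of cosets, and a polynomial bound is impossible \cite{Eb}.

Bounds of the form $\exp((C\log K)^{C})$ were recently obtained by Gupta
\cite{Gu} and announced by Jing and Tran \cite{JT}. The exponent is not
specified in the main theorem of \cite{JT}, and it is already $9$ at the step of
their argument which corresponds to our Theorem \ref{t:rot}. (We know \cite{Gu}
only from excerpts and from the account in \cite{JT}, so our numerical
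comparisons are with \cite{JT}.) Our main result has the exponent $5/2+\eps$.

{\it {\bf (A).} Every $K$-approximate group $A$ is covered by
$$\exp\big(C_\eps(\log K)^{5/2+\eps}\big)$$
left cosets of a group $\Gamma$ which has a finite normal subgroup
$H\subseteq A^{C_\eps}$ with $\Gamma/H$ nilpotent. The rank and class of
$\Gamma/H$ are polylogarithmic in $K$, and its Hirsch length is at most
$C_\eps\log K$.} (see Theorem \ref{t:main}, Section 6)

For torsion-free groups, among them the Baumslag--Solitar groups and the
ordered groups, the statement is simpler.

{\it {\bf (B).} If $S$ lies in a torsion-free group and $|S^2|\le K|S|$, then $S$
is covered by $\exp(C_\eps(\log K)^{5/2+\eps})$ left cosets of a nilpotent
subgroup of Hirsch length at most $C_\eps\log K$.}
(see Corollary \ref{c:doubling}, Section 6)

We do not know whether $5/2$ is best possible. Unlike \cite{BGT}, we do not
construct a nilprogression, and we place $H$ in $A^{C_\eps}$ rather than in $A^4$.

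\medskip

Topic (a) goes back to Sanders \cite{Sa} and to Croot and Sisask \cite{CS}, who
found large sets $X$ with $X^m\subseteq A^4$. In their results $\log(|A|/|X|)$ is
bounded at best by a power of $m$. The argument outlined in \cite{JT} gives
$O(\log^9K+\log^6K\log m)$, with $A^6$ in place of $A^4$. We prove:

{\it {\bf (C).} For each $m\ge2$ there is a symmetric set $X\subseteq A^2$ with
$X^m\subseteq A^C$ and $|X|\ge\exp(-C\log^2K\,\log(m\log 2K))\,|A|$.}
(see Corollary \ref{c:periods}, Section 3)

The almost periods are the elements which hardly move an extremal pair of random
paths. The pair maximizes a weighted entropy minus a multiple of the expected
distance between the two endpoints.

\medskip

In topic (b) we linearize the equation satisfied by this pair. Each almost
period then acts, approximately, as a rigid motion of a space of dimension
$D=O(\log^2K)$. Those with a small rotation generate a finite-by-nilpotent
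group. The pigeonhole principle in the orthogonal group would find them at a
loss of about $\exp(D^2)$, which means the exponent $4$. The central step of the
paper avoids this loss.

{\it {\bf (D).} At least $\exp(-C_\eps(\log K)^{5/2+\eps})|A|$ elements of $A^2$
are almost periods with a small rotation.} (see Theorem \ref{t:rot}, Section 5)

To prove (D), we determine the rotation of a random almost period from noisy
observations which carry little information. One method works when the
uncertainty is spread over many directions, and another when it is spread over
few. The second method is the reason for using paths with increasing weights
instead of single random elements.

Several ingredients have predecessors. Studying an extremizer of an entropy
functional is the strategy of Gowers, Green, Manners and Tao \cite{GGMT}. Jing
and Tran \cite{JT} obtain an inequality like \eqref{e:quasi} below from a
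spectral subspace at a different self-consistent point. Conditioning on samples
in order to remove correlations is the pinning method of Montanari \cite{Mo} and
of Raghavendra and Tan \cite{RT}; see \cite{JKR} for its use in mean-field
models. The recursion \eqref{e:rec} has the form of Parisi's recursion for spin
glasses. Section 6 uses the classical method of shortest generators
\cite{BK,BGT} and a sumset inequality in the manner of \cite{MRSZ}.

\medskip

We now fix the notation. All random variables are discrete, and $\HH$, $\II$ and
$\DD$ denote entropy, mutual information and relative entropy. We write $|v|$
for the Euclidean norm of a vector, and $\|M\|$ and $\|M\|_2$ for the operator and
Hilbert--Schmidt norms of a matrix. Symmetric matrices are ordered by $\preceq$.

Throughout, $A$ is a $K$-approximate group, $G=\langle A\rangle$, and $\ell(x)$ is
the word length of $x$ with respect to $A$. We fix an integer $j\ge1$. The
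letters $C,c$ denote positive constants which depend {\bf only} on $j$ and may
change from line to line. We put
$$d=\max(\log 2K,d_0),\qquad \theta=d^{3/j},\qquad w_t=\theta^t\quad(0\le t\le j),$$
where $d_0$ is sufficiently large in terms of $j$. Since $|A^n|\le K^n|A|$, the
weights $2^{-\ell(x)-1}K^{-\ell(x)}|A|^{-1}$ have sum at most $1$. Hence every random
$x\in G$ satisfies
\begin{equation}\label{e:ent}
\HH(x)\le\log|A|+d\,(\E\ell(x)+1).
\end{equation}

Only one result of additive combinatorics will be quoted.

{\bf Theorem T} (Tao \cite[Theorem 4.6]{Tao}). {\it There is an absolute constant
$C_0$ such that every finite non-empty set $S$ with $|S^2|\le K|S|$ is covered by
$K^{C_0}$ left translates of a $K^{C_0}$-approximate group of size at most
$K^{C_0}|S|$.}

We also need three standard facts about information.

\begin{lemma}\label{l:info}
\begin{itemize}
\item[(a)] For probability measures $\alpha,\beta$ and a real function $f$,
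$$|\E_\alpha f-\E_\beta f|^2\le2(\E_\alpha f^2+\E_\beta f^2)\,\DD(\alpha\|\beta).$$
\item[(b)] Let $g$ take finitely many values, and let $Z_1,Z_2,\dots$ be
independent and identically distributed given $g$. Put
$a_n=\II(g;Z_{n+1}\mid Z_{\le n})$. Then
$$\II(g;Z_{\le n})=a_0+\dots+a_{n-1},\qquad
a_n-a_{n+1}=\II(Z_{n+1};Z_{n+2}\mid Z_{\le n}).$$
\item[(c)] Let $g$ be uniform on a finite set $B$, and let $g'$ be a conditionally
independent copy of $g$ given $Z$. Suppose that $(g',g)\in\mathcal R$ with
probability at least $1/2$. Then for some $g_0\in B$ there are at least
$\frac14e^{-2\II(g;Z)}|B|$ elements $b\in B$ with $(g_0,b)\in\mathcal R$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), factor $\alpha-\beta=(\sqrt\alpha-\sqrt\beta)(\sqrt\alpha+\sqrt\beta)$ and use the
Cauchy--Schwarz inequality and $\sum(\sqrt\alpha-\sqrt\beta)^2\le\DD(\alpha\|\beta)$.
Part (b) is the chain rule; for the second identity, expand
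$\II(g,Z_{n+1};Z_{n+2}\mid Z_{\le n})$ in two ways. For (c), let $p$ be the density of
$\mathcal R$ in $B\times B$. Data processing gives
$\II(g;Z)\ge\II(g;g')\ge\frac12\log\frac1p-\log2$.
\end{proof}

\section{An extremal pair of random paths}

A {\it path} is a sequence $\mathbf x=(x_0,\dots,x_j)$ in $G$ with $x_t\in x_{t-1}A$.
We consider laws $P$ on paths with $\E\ell(x_0)<\infty$, and we put
$$\cH(P)=\sum_{t=0}^jw_t\big(\HH(x_t\mid x_0,\dots,x_{t-1})-\log|A|\big).$$
If $\mathbf x$ and $\mathbf y$ are independent paths with laws $P^1$ and $P^2$, we put
$$\Phi(P^1,P^2)=\cH(P^1)+\cH(P^2)-4d\,\E\,\ell(x_j^{-1}y_j).$$
The group acts on paths and their laws by left translation, and on functions by
$(gf)(x)=f(g^{-1}x)$. Translating both laws by $g$ does not change $\Phi$.

We first optimize over one law. Call $\phi:G\to\R$ {\it admissible} if
$\|\phi+4d\ell\|_\infty\le Cd$; the constants below depend on this $C$. Define
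$\phi_j=\phi$ and, for $1\le t\le j$,
\begin{equation}\label{e:rec}
\phi_{t-1}(x)=w_t\log\Big(\frac1{|A|}\sum_{a\in A}e^{\phi_t(xa)/w_t}\Big).
\end{equation}
Let $P_\phi$ be the law of the Markov chain whose initial distribution is
proportional to $e^{\phi_0}$ and whose transition probabilities are
$$p_t(x,x')=|A|^{-1}e^{(\phi_t(x')-\phi_{t-1}(x))/w_t}\qquad(x'\in xA).$$
For a function $f$ on $G$ we write, with respect to this chain,
$$f_t(x)=\E[f(x_j)\mid x_t=x],\qquad \Delta_tf=f_t(x_t)-f_{t-1}(x_{t-1}),\qquad
s_f=\sum_{t=0}^j\frac{\Delta_tf}{w_t},$$
where $f_{-1}$ means the constant $\E f(x_j)$.

\begin{lemma}\label{l:gibbs}
Let $\phi$ be admissible. Then $P_\phi$ is well defined, and:
\begin{itemize}
\item[(a)] $p_t\le e^{Cd}/|A|$, and $P_\phi(\ell(x_0)\ge C+n)\le e^{-d(n+1)}$ for $n\ge0$.
\item[(b)] $P_\phi$ is the unique maximizer of $\cH(P)+\E_P\phi(x_j)$.
\item[(c)] The derivative of $\log P_\phi(\mathbf x)$ in a bounded direction $f$ is
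$s_f(\mathbf x)$. Its first and second derivatives with respect to the supremum
norm are bounded by $C$, uniformly in $\mathbf x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By induction every $\phi_t$ is within $Cd$ of $-4d\ell$. This bounds $p_t$. Also
$\sum_{x\in A}e^{\phi_0(x)}\ge|A|e^{-Cd}$, while the elements of length $n$ contribute
at most $|A|e^{Cd-3dn}$ to $\sum e^{\phi_0}$.

(b) Let $D_t$ be the relative entropy of the law of $x_t$ given the past under
$P$, with respect to that under $P_\phi$, averaged under $P$. The terms $\phi_t(x_t)$
telescope, and we get
\begin{equation}\label{e:gibbs}
\cH(P)+\E_P\phi(x_j)=\log\Big(\frac1{|A|}\sum_xe^{\phi_0(x)}\Big)-\sum_{t=0}^jw_tD_t.
\end{equation}

(c) By \eqref{e:rec}, the derivative of $\phi_t$ in the direction $f$ is $f_t$. This
gives the formula. The derivative of $f_t(x)$ in a direction $h$ is
$\E[f(x_j)\sum_{r>t}\Delta_rh/w_r\mid x_t=x]$, and similarly for $f_{-1}$. It is at most
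$C\|f\|_\infty\|h\|_\infty$ in absolute value.
\end{proof}

We record a consequence of (a). If $\mathbf x,\mathbf y$ have laws of this kind and
$0\le F(\mathbf x,\mathbf y)\le d^C$, then
\begin{equation}\label{e:tail}
\E\big[F\cdot(1+\ell(x_0)+\ell(y_0))^2\big]\le C(\E F+1).
\end{equation}

For an admissible pair $\phi=(\phi^1,\phi^2)$, let $\mathbf x,\mathbf y$ have the laws
$P_{\phi^1},P_{\phi^2}$, and define the pair $\Psi(\phi)$ by
$$\Psi(\phi)^1(x)=-4d\,\E\ell(x^{-1}y_j),\qquad \Psi(\phi)^2(y)=-4d\,\E\ell(x_j^{-1}y).$$
The map $\Psi$ commutes with translations.

\begin{theorem}\label{t:pair}
There is an admissible pair $\phi=\Psi(\phi)$ such that $\Phi$ attains its maximum at
$(P_{\phi^1},P_{\phi^2})$.
\end{theorem}

\begin{proof}
If the starting points and all steps are uniform on $A$, then
$\Phi\ge-4d(2j+2)$. Now take any pair, and let $m=\E\ell(x_j^{-1}y_j)$. After a common
translation we have $\E\ell(x_j)\le m$, and hence $\E\ell(y_j)\le2m$. The terms of $\cH$
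with $t\ge1$ are non-positive, so \eqref{e:ent} gives
$\Phi\le d(3m+2j+2)-4dm$. Thus $\Phi$ is bounded above, and there is a maximizing
sequence along which $\E\ell(y_j)\le C$.

In each term of the sequence, replace $P^1$ and then $P^2$ by the optimal law
given the other one. By Lemma \ref{l:gibbs}, the new laws come from admissible
pairs, with a uniform constant. Pass to a subsequence along which these pairs
converge pointwise. By \eqref{e:gibbs} and dominated convergence, the limit gives
a maximizer $(P^1,P^2)$, whose endpoints have expected length at most $C$. Put
$\phi^1(x)=-4d\,\E\ell(x^{-1}y_j)$ and $\phi^2(y)=-4d\,\E\ell(x_j^{-1}y)$ for this maximizer.
The uniqueness in Lemma \ref{l:gibbs}(b) gives $P^i=P_{\phi^i}$.
\end{proof}

From now on $\phi$ is this pair, and $\mathbf x,\mathbf y$ are independent paths with laws
$P^1=P_{\phi^1}$ and $P^2=P_{\phi^2}$. The {\it displacement} of $g\in G$ is
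$$\delta(g)=\|g\phi-\phi\|_\infty.$$
It satisfies $\delta(g^{-1})=\delta(g)$ and $\delta(gh)\le\delta(g)+\delta(h)$. By \eqref{e:rec}, we also
have $\|g\phi^i_t-\phi^i_t\|_\infty\le\delta(g)$. So for both chains
\begin{equation}\label{e:inv}
p_t(gx,gx')=e^{O(\delta(g))}p_t(x,x'),\qquad P^i(g\mathbf x)=e^{O(\delta(g))}P^i(\mathbf x).
\end{equation}
The endpoint $x_j$ lies in some fixed power $A^{C}$ with probability at least $0.9$.
If $\delta(g)$ is small, then $gx_j$ lies there with probability at least $1/2$, so both
events can occur together. Hence
\begin{equation}\label{e:proper}
\delta(g)\le c\quad\text{implies}\quad g\in A^C.
\end{equation}

\section{A large set of almost periods}

Here we use the fact that the maximum in Theorem \ref{t:pair} is global.

\begin{theorem}\label{t:periods}
For every $0<\eta\le1$ there are $a\in A$ and $B\subseteq a^{-1}A$ such that $\delta\le\eta$ on
$B$ and
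$$|B|\ge\exp\big(-Cd^2\log(d/\eta)\big)|A|.$$
\end{theorem}

\begin{proof}
Let $g$ have any distribution on $A$, independently of $\mathbf x,\mathbf y$, and let
$\bar P^1,\bar P^2$ be the laws of $g\mathbf x,g\mathbf y$. Since $w_t\ge1$,
$$\cH(\bar P^1)-\cH(P^1)=\sum_tw_t\,\II(g;gx_t\mid gx_0,\dots,gx_{t-1})\ge\II(g;gx_j),$$
and similarly for $\bar P^2$. Let $g'$ be an independent copy of $g$. The inequality
$\Phi(\bar P^1,\bar P^2)\le\Phi(P^1,P^2)$ gives
$$\II(g;gx_j)+\II(g;gy_j)\le4d\big(\E\ell((gx_j)^{-1}g'y_j)-\E\ell((gx_j)^{-1}gy_j)\big).$$
On the right, one function is integrated against the law of $(gx_j,gy_j)$ and
against the product of its marginals. Its second moments are at most $C$, so
Lemma \ref{l:info}(a) applies. Since $gx_j$ and $gy_j$ are independent given $g$, we
obtain
\begin{equation}\label{e:key}
\II(g;gx_j,gy_j)\le Cd\sqrt{\II(gx_j;gy_j)}.
\end{equation}

Now let $g$ be uniform on $A$. Let $Z_1,Z_2,\dots$ be copies of $(gx_j,gy_j)$, formed with
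the same $g$ and with fresh paths. Apply \eqref{e:key} conditionally on $Z_{\le n}$,
and average. The information between the two coordinates of $Z_{n+1}$ equals that
between the first coordinate of $Z_{n+1}$ and the second of $Z_{n+2}$. So
Lemma \ref{l:info}(b) gives
$$a_n^2\le Cd^2(a_n-a_{n+1}).$$
Hence $a_0\le Cd^2$, and $1/a_{n+1}\ge1/a_n+c/d^2$ as long as $a_{n+1}>0$. Therefore
$$a_n\le\frac{Cd^2}{n+1},\qquad \II(g;Z_{\le n})\le Cd^2\log(2n).$$

Let $\nu$ be the law of $y_j$, and let $\bar\nu$ be the mean of $g\nu$ given $Z_{\le n}$. For every
$x$, the function $y\mapsto\ell(x^{-1}y)-\ell(x)$ is bounded in absolute value by $\ell(y)$. Since
$\phi=\Psi(\phi)$, Lemma \ref{l:info}(a) gives
$$\big\|g\phi^1-\E[g\phi^1\mid Z_{\le n}]\big\|_\infty\le Cd\sqrt{\DD(g\nu\|\bar\nu)}.$$
The mean of $\DD(g\nu\|\bar\nu)$ is at most $a_n$, and the same argument applies to $\phi^2$.
So if $g'$ is now a conditionally independent copy of $g$ given $Z_{\le n}$, then
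$\E\delta(g'^{-1}g)\le Cd\sqrt{a_n}$. This is at most $\eta/2$ for $n=\lceil Cd^4/\eta^2\rceil$.
Markov's inequality and Lemma \ref{l:info}(c) finish the proof.
\end{proof}

\begin{corollary}\label{c:periods}
For every $m\ge2$ there is a symmetric set $X\subseteq A^2$ with $X^m\subseteq A^C$ and
$|X|\ge\exp(-C\log^2K\,\log(m\log2K))|A|$, where $C$ is absolute.
\end{corollary}

\begin{proof}
Take $j=1$ and $X=\{g\in A^2:\delta(g)\le c/m\}$. Apply Theorem \ref{t:periods} and
\eqref{e:proper}.
\end{proof}

\section{A matrix model for the almost periods}

\begin{theorem}\label{t:model}
There are an integer $0\le D\le Cd^2$, a number $\delta_0=d^{-C}$ and maps
$u:G\to\R^{D\times D}$, $v:G\to\R^D$ with the following property. Let $M(g)$ be the
$D\times(D+1)$ matrix $(u(g)-I,\ v(g))$. Then $M(1)=0$, and whenever
$\delta(g),\delta(h)\le\delta_0$ we have
\begin{gather}
\delta(g)\le\delta_0|v(g)|,\qquad |v(g)|\le d^C\delta(g),\label{e:detect}\\
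\|u(gh)-u(g)u(h)\|\le d^C\delta(g)\delta(h),\label{e:mult}\\
\|M(gh)-M(g)-M(h)\|\le2\|M(g)\|\,\|M(h)\|.\label{e:quasi}
\end{gather}
\end{theorem}

\begin{proof}
Let $\cB$ be the space of pairs $f=(f^1,f^2)$ of bounded functions on $G$. We write
$\|\cdot\|_\infty$ both for its norm and for the norm of operators on it. By
Lemma \ref{l:gibbs}(a),(c) and the bound $|\ell(x^{-1}y)-\ell(x)|\le\ell(y)$, the first two
derivatives of $\Psi$ are bounded by $Cd$ on the ball of radius $1$ about $\phi$. Let
$L:\cB\to\cB$ be the derivative at $\phi$. The point $g\phi$ is also fixed by $\Psi$, and the
derivative there is $gLg^{-1}$. So for $\delta(g)\le1$,
\begin{equation}\label{e:taylor}
\|(1-L)(g\phi-\phi)\|_\infty\le Cd\,\delta(g)^2,\qquad \|gLg^{-1}-L\|_\infty\le Cd\,\delta(g).
\end{equation}

{\bf Step 1: the spectrum of $L$.} For functions $f,h$ on $G$, put
$$\langle f,h\rangle_i=\sum_{t=0}^jw_t^{-1}\,\E_{P^i}[\Delta_tf\,\Delta_th]=\E_{P^i}[s_f\,h(x_j)].$$
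The second equality holds because martingale differences are orthogonal. For the
same reason, $\langle f,f\rangle_i$ is at most the variance of $f(x_j)$. Give $\cB$ the form
$\langle f,h\rangle=\langle f^1,h^1\rangle_1+\langle f^2,h^2\rangle_2$. Let $\cE$ be the associated Hilbert space
and $\iota:\cB\to\cE$ the natural map, which has norm at most $2$.

By Lemma \ref{l:gibbs}(c), $(Lf)^1(x)=-4d\langle f^2,\kappa_x\rangle_2$, where
$\kappa_x(y)=\ell(x^{-1}y)-\ell(x)$, and symmetrically for $(Lf)^2$. We have
$\langle\kappa_x,\kappa_x\rangle_i\le C$ for all $x$. Thus $L=L_0\iota$ with $L_0:\cE\to\cB$, and by Bessel's
inequality
\begin{equation}\label{e:bessel}
\sum_n|(L_0e_n)^i(x)|^2\le Cd^2
\end{equation}
for every orthonormal system $(e_n)$ and all $i,x$. Moreover,
\begin{equation}\label{e:sym}
\langle h,Lf\rangle=-4d\,\E\big[\ell(x_j^{-1}y_j)\big(s_{h^1}(\mathbf x)s_{f^2}(\mathbf y)+s_{f^1}(\mathbf x)s_{h^2}(\mathbf y)\big)\big].
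\end{equation}
So $\iota L_0$ is self-adjoint, with Hilbert--Schmidt norm at most $Cd$.

At most $Cd^2$ eigenvalues exceed $1/5$. Hence some $\lambda_0\in[1/4,1/2]$ is at distance
at least $c/d^2$ from the spectrum. Let $e_1,\dots,e_D$ be orthonormal eigenvectors for
all the eigenvalues $\lambda_1,\dots,\lambda_D$ larger than $\lambda_0$. We identify $e_n$ with
$\lambda_n^{-1}L_0e_n\in\cB$, and we put $\Pi f=\sum_n\langle f,e_n\rangle e_n$.

{\bf Step 2: almost invariance of $\Pi$.} We have
$$(z-L)^{-1}=z^{-1}\big(1+L_0(z-\iota L_0)^{-1}\iota\big).$$
This operator has norm at most $d^C$ on a circle with diameter $[\lambda_0,Cd]$ which
encloses $\lambda_1,\dots,\lambda_D$. Its integral over the circle is $2\pi i\,\Pi$. The resolvent
identity and \eqref{e:taylor} give $\|g\Pi g^{-1}-\Pi\|_\infty\le d^C\delta(g)$ for $\delta(g)\le1$. Hence
\begin{equation}\label{e:leak}
\|(1-\Pi)g\Pi\|_\infty+\|\Pi g(1-\Pi)\|_\infty\le d^C\delta(g).
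\end{equation}

{\bf Step 3: the maps.} In the basis $(e_n)$, let $u(g)$ be the matrix of $\Pi g\Pi$, and
let $v_0(g)$ be the coordinate vector of $\Pi(g\phi-\phi)$. Clearly $|v_0(g)|\le2\delta(g)$.

On the orthogonal complement of the $e_n$ we have $1-\iota L_0\succeq1/2$. So every
$f\in\cB$ satisfies
$$\|f\|_\infty\le\|(1-L)f\|_\infty+Cd\|\iota f\|_\cE\le Cd\big(\|(1-L)f\|_\infty+\|\iota\Pi f\|_\cE\big).$$
For $f=g\phi-\phi$, this and \eqref{e:taylor} give $\delta(g)\le Cd^2\delta(g)^2+Cd|v_0(g)|$. Take
$\delta_0=d^{-3}$. Then $\delta(g)\le Cd|v_0(g)|$ whenever $\delta(g)\le\delta_0$.

The differences $u(gh)-u(g)u(h)$ and $v_0(gh)-v_0(g)-u(g)v_0(h)$ represent
$\Pi g(1-\Pi)h\Pi$ and $\Pi g(1-\Pi)(h\phi-\phi)$. By \eqref{e:leak}, both have norm at most
$d^C\delta(g)\delta(h)$. This proves \eqref{e:mult}. Put $v=\beta v_0$, where $\beta$ is a large fixed
power of $d$. Then \eqref{e:detect} holds, and $M(gh)-M(g)-M(h)$ differs from
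$(u(g)-I)M(h)$ by at most
$$\beta d^C\delta(g)\delta(h)\le\beta^{-1}d^{C}|v(g)||v(h)|\le\|M(g)\|\|M(h)\|.$$
This proves \eqref{e:quasi}.
\end{proof}

We call $u(g)$ the {\it rotation} of $g$. The next lemma shows how it can be seen on
the paths. Let $\mathbf e^i=(e_1^i,\dots,e_D^i)^{\top}:G\to\R^D$. For $0\le t\le j$, with conditional
expectations taken under $P^i$, define
$$\xi^i_t=w_t^{-1/2}(\mathbf e^i_t-\mathbf e^i_{-1}),\qquad
\Sigma^i_t=\E_{P^i}\big[\xi^i_t(x_t)\xi^i_t(x_t)^{\top}\big],\qquad \Sigma=\sum_{i=1,2}\ \sum_{t<j}\Sigma^i_t,$$
$$\sigma^i(\mathbf x)=(1-\theta^{-1})\sum_{t<j}w_t^{-1/2}\xi^i_t(x_t),\qquad
\Lambda=-4d\,\E\big[\ell(x_j^{-1}y_j)\,\sigma^1(\mathbf x)\sigma^2(\mathbf y)^{\top}\big].$$
Note that $\sigma^i$ does not depend on the last point of the path.

\begin{lemma}\label{l:features}
\begin{itemize}
\item[(a)] $|\xi^i_t|\le Cd$, $\ \Sigma^i_t\preceq I$, $\ \Sigma\succeq I/2$, and for $t<j$,
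$$\E_{P^i}[\xi^i_{t+1}(x_{t+1})\mid x_t]=\theta^{-1/2}\xi^i_t(x_t).$$
\item[(b)] $\E[\sigma^i\sigma^{i\top}]\preceq CI$ and $\Lambda+\Lambda^{\top}\succeq I/5$.
\item[(c)] Let $\delta(a),\delta(b)\le\eta\le\delta_0$. Up to errors of norm at most $d^C\eta$,
$$u(a)^{\top}u(a)=I,\qquad \xi^i_t(ax)=u(a)\xi^i_t(x)\quad(x\in G),$$
$$-4d\,\E\big[\ell((ax_j)^{-1}by_j)\,\sigma^1(\mathbf x)\sigma^2(\mathbf y)^{\top}\big]=u(a)^{\top}\Lambda u(b).$$
In particular, taking $a=b$, the matrices $\Lambda$ and $\Lambda^{\top}$ commute with $u(a)$ up to
such an error.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{e:bessel}, $|\mathbf e^i|\le Cd$. Put $R^i_t=\E[\Delta_t\mathbf e^i(\Delta_t\mathbf e^i)^{\top}]$. Orthonormality
says that $\sum_{i,t}R^i_t/w_t=I$, while $w_t\Sigma^i_t=\sum_{r\le t}R^i_r$. The weights increase, so
$\Sigma^i_t\preceq I$. Also $\sum_i\sum_{t\le j}\Sigma^i_t\succeq I$, and $\tr\Sigma^i_j\le Cd^2/w_j=C/d$. Hence $\Sigma\succeq I/2$.
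The last identity is the martingale property.

(b) The first bound follows from (a). By summation by parts,
$s_{\mathbf e^i}=\sigma^i+w_j^{-1/2}\xi^i_j(x_j)$. Substitute this in \eqref{e:sym}. By independence and the
Cauchy--Schwarz inequality, the terms containing $\xi^i_j$ have operator norm at most
$Cd\,w_j^{-1/2}=Cd^{-1/2}$. So $\Lambda+\Lambda^{\top}$ is within $Cd^{-1/2}$ of
$\operatorname{diag}(\lambda_1,\dots,\lambda_D)\succeq I/4$.

(c) All the equalities which follow hold up to $d^C\eta$. By \eqref{e:leak},
$\mathbf e^i(x)=u(a)^{\top}\mathbf e^i(ax)$. By \eqref{e:inv}, the same holds for each $\mathbf e^i_t$, $-1\le t\le j$. Insert
this in $\sum R^i_t/w_t=I$, and change variables from $\mathbf x$ to $a\mathbf x$ using \eqref{e:inv}. We get
$u(a)^{\top}u(a)=I$, and then the formula for $\xi^i_t$. Consequently
$\sigma^1(\mathbf x)=u(a)^{\top}\sigma^1(a\mathbf x)$ and $\sigma^2(\mathbf y)=u(b)^{\top}\sigma^2(b\mathbf y)$. The same change of variables
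gives the last formula.
\end{proof}

\section{Almost periods with a small rotation}

Put $\rho=d^{-20}$ and
$$U=\{g\in G:\ \delta(g)\le\delta_0,\ \|M(g)\|\le\rho\}.$$

\begin{theorem}\label{t:rot}
We have $|U\cap A^2|\ge\exp(-C\theta d^{5/2}\log^5d)\,|A|$.
\end{theorem}

We use the following notation in this section. Let $\eta=d^{-C_1}$, where the constant
$C_1$ is chosen last. A quantity is {\it negligible} if its norm is at most $d^C\eta$, with
$C$ independent of $C_1$. The sign $\approx$ means equality up to a negligible quantity.

Let $g$ be a random element with finitely many values, all satisfying $\delta(g)\le\eta$.
Let $O=O(g)$ be an orthogonal matrix with $O\approx u(g)$; it exists by
Lemma \ref{l:features}(c). Put
$$\bar O=\E O,\qquad T=\bar O^{\top}\bar O,\qquad V=I-T=\E(O-\bar O)^{\top}(O-\bar O),\qquad \Var O=\tr V.$$
An {\it observation} is a random variable $Z$ defined jointly with $g$. Its {\it price} is
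$\II(g;Z)$, and the variance which remains after it is
$$\Var(O\mid Z)=\E\|O-\E[O\mid Z]\|_2^2.$$
A {\it band of $V$ at level $\alpha$} is the spectral projection of $V$ for the interval
$(\alpha,2\alpha]$, where $\alpha$ is a power of $2$ in $[d^{-50},1/2]$.

Let $h_m$ be a product of $m$ factors $g_1^{-1}g_2$, where all the $2m$ elements are fresh
independent copies of $g$. For $m\le d^{50}$, the displacement of $h_m$ is negligible, so
$h_m$ and $gh_m$ lie in $A^C$. By \eqref{e:mult},
\begin{equation}\label{e:walk}
\E[u(gh_m)\mid g]\approx OT^m.
\end{equation}
If $0\le m\le1/(4\alpha)$, then $T^m\succeq1/2$ on the range of the band at level $\alpha$. So the noise
$h_m$ does little harm in that band. The next lemma shows that it lowers the price
of an observation by a factor $\alpha$.

A {\it probe} is a pair $(S,Y)$ of random variables, independent of $g$ and $h_m$, such that
$Y\in G$, $\E\ell(Y)\le C$, and every value of $Y$ has probability at most $e^{Cd}/|A|$ given $S$.

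\begin{lemma}\label{l:noise}
Given at most $2j$ probes and a level $\alpha$, there is an integer $0\le m\le1/(4\alpha)$ such
that for each of the probes the observation $(S,gh_mY)$ has price at most $C\alpha d$.
\end{lemma}

\begin{proof}
The price is $\HH(gh_mY\mid S)-\HH(h_mY\mid S)$. Multiplying on the left by an independent
copy of $g^{-1}$ cannot decrease entropy. So the price is at most
$\HH(h_{m+1}Y\mid S)-\HH(h_mY\mid S)$. The sum of these differences over $0\le m\le1/(4\alpha)$ is at
most $Cd$, by \eqref{e:ent} and $\HH(Y\mid S)\ge\log|A|-Cd$. Sum over the probes as well, and
choose the best $m$.
\end{proof}

Our first method is cheap for a band of large rank. It rests on the fact that
translations preserve distances.

\begin{lemma}\label{l:large}
Let $J$ be a band of $V$ of rank $r\ge1$. Then there is an observation $Z$ of price at most
$Cd^4/r$ such that $\Var(O\mid Z)\le\Var O-\frac12\tr(JV)$.
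\end{lemma}

\begin{proof}
Let $\alpha$ be the level of $J$. By Lemma \ref{l:gibbs}(a), the pairs
$((x_0,\dots,x_{j-1}),x_j)$ and $((y_0,\dots,y_{j-1}),y_j)$ are probes. Take $m$ from
Lemma \ref{l:noise}, and form the observations
$$Z^1=(x_0,\dots,x_{j-1},X),\quad X=gh_mx_j;\qquad Z^2=(y_0,\dots,y_{j-1},Y),\quad Y=gh'_my_j,$$
where $h'_m$ is an independent copy of $h_m$. Let $Z_1,Z_2,\dots$ be copies of $(Z^1,Z^2)$ which are
independent given $g$. In the notation of Lemma \ref{l:info}(b), $a_0\le C\alpha d$. So for any
$n_0\ge1$ there is $0\le n<n_0$ such that $Z=Z_{\le n}$ satisfies
\begin{equation}\label{e:pin}
\II(g;Z)\le Cn\alpha d,\qquad \II(Z^1;Z^2\mid Z)\le a_n-a_{n+1}\le C\alpha d/n_0.
\end{equation}
Here $(Z^1,Z^2)$ is a further copy. Put $\bar O_Z=\E[O\mid Z]$ and $V'=I-\E[\bar O_Z^{\top}\bar O_Z]$. Then
$\tr V'=\Var(O\mid Z)$ and $0\preceq V'\preceq V$.

We compare two laws of $(Z,Z^1,Z^2)$. The first is the true one. In the second, $Z^2$ is
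formed with a copy $g'$ of $g$ which is conditionally independent given $Z$. The relative
entropy of the first law with respect to the second is $\II(Z^1;Z^2\mid Z)$. The matrix
$$F=-4d\,\ell(X^{-1}Y)\,\sigma^1(\mathbf x)\sigma^2(\mathbf y)^{\top}$$
is a function of $(Z^1,Z^2)$. By Lemma \ref{l:features}(c) and \eqref{e:walk}, the difference of
its two means is
$$\approx T^m\big(\E[O^{\top}\Lambda O]-\E[\bar O_Z^{\top}\Lambda\bar O_Z]\big)T^m\approx\Lambda N,\qquad N=T^mV'T^m.$$

Let $\|W\|_2=1$. Under both laws, $\mathbf x$ and $\mathbf y$ are independent with laws $P^1$ and $P^2$. So
$\E(\sigma^{1\top}W\sigma^2)^2\le C$ by Lemma \ref{l:features}(b). Also $\ell(X^{-1}Y)\le C+\ell(x_0)+\ell(y_0)$.
By \eqref{e:tail}, both second moments of $\tr(W^{\top}F)$ are at most $Cd^2$. Apply
Lemma \ref{l:info}(a) and take the supremum over $W$. Up to a negligible term, we get
$$\|\Lambda N\|_2\le Cd\sqrt{\alpha d/n_0}.$$
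The same bound holds for $\Lambda^{\top}N\approx N\Lambda^{\top}=(\Lambda N)^{\top}$. Since $\Lambda+\Lambda^{\top}\succeq I/5$, it holds for
$N$, with a larger constant. Now $J$ commutes with $T$, and $T^m\succeq1/2$ on its range. So,
again up to a negligible term,
$$\tr(JV')\le\sqrt r\,\|JV'J\|_2\le4\sqrt r\,\|N\|_2\le Cd\sqrt{r\alpha d/n_0}.$$

Choose $n_0=\lceil C'd^3/(\alpha r)\rceil$ with $C'$ large. Then $\tr(JV')\le\alpha r/2\le\frac12\tr(JV)$. Together
with $V'\preceq V$, this gives the required decrease. By \eqref{e:pin}, the price is at most
$Cd^4/r$.
\end{proof}

The second method is a linear regression, and it is cheap for small rank.

\begin{lemma}\label{l:small}
Let $J$ be a band of $V$, and let $J'$ be an orthogonal projection of rank $r'$. Suppose that
$b=\E\|J'(O-\bar O)J\|_2^2\ge d^{-50}$. Then there is an observation $Z$ of price at most
$C\theta dr'\,(\Var O)/b$ such that $\Var(O\mid Z)\le\Var O-b/2$.
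\end{lemma}

\begin{proof}
Let $J$ have level $\alpha$ and rank $r$. For $i=1,2$ and $t<j$, put
$$\omega(x)=\kappa^{-1}\big(1+|J\Sigma^{-1}\xi^i_t(x)|^2\big),$$
where $\kappa$ is chosen so that $\E_{P^i}\omega(x_t)=1$. By Lemma \ref{l:features}(a), $1\le\kappa\le1+4r$.
Let $S$ have density $\omega$ with respect to the law of $x_t$ under $P^i$, and let $Y$ be obtained
from $S$ by the transition $p_{t+1}$ of that chain. By Lemma \ref{l:gibbs}(a) and
\eqref{e:tail}, this is a probe. Take $m$ from Lemma \ref{l:noise} for these $2j$ probes.

Let $W=\Sigma^{-1}T^{-m}J$, where $T^m$ is inverted on the range of $J$. From the observation
$(S,gh_mY)$ we can compute the matrix
$$\Theta^i_t=\frac{\sqrt\theta}{\omega(S)}\,J'\,\xi^i_{t+1}(gh_mY)\,\xi^i_t(S)^{\top}W.$$
By Lemma \ref{l:features}(a),(c) and \eqref{e:walk}, $\E[\Theta^i_t\mid g]\approx J'OT^m\Sigma^i_tW$. So the sum
$\Theta$ of these $2j$ matrices satisfies
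$$\E[\Theta\mid g]\approx J'OT^m\Sigma W=J'OJ.$$
Next, $|W^{\top}\xi^i_t|^2\le4\kappa\omega$. Hence, by \eqref{e:inv} and $\Sigma^i_{t+1}\preceq I$,
$$\E\|\Theta^i_t\|_2^2\le4\theta\kappa\,\E\,|J'\xi^i_{t+1}(gh_mx_{t+1})|^2\le C\theta rr',$$
where $x_{t+1}$ has its law under $P^i$.

Let $Z$ consist of $n=\lceil C'\theta rr'/b\rceil$ copies of each of the $2j$ observations, all independent
given $g$. If $C'$ is large, the average of the $n$ copies of $\Theta$ estimates $J'OJ$ with mean
square error at most $b/2$. The conditional mean $\E[O\mid Z]$ does at least as well in this
block. In the orthogonal complement of the block it does at least as well as $\bar O$. So the
variance decreases by at least $b/2$. The price is at most $Cn\alpha d$. This is of the required
size, because $\alpha r\le\Var O$ and $b\le\Var O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rot}]
Put $\tau=\rho^2/128$ and $\gamma=c/\log^2d$.

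{\bf Claim.} If $\Var O\ge\tau$, then there is an observation $Z$ of price at most
$C\theta d^{5/2}\log^2d$ with $\Var(O\mid Z)\le(1-\gamma/2)\Var O$.

The pair $(g^{-1},O^{\top})$ also satisfies the assumptions of this section. Its variance matrix
is $V^*=\E(O-\bar O)(O-\bar O)^{\top}$. The eigenvalues of $V$ which belong to no band have sum at
most $2Dd^{-50}\le\tau/4$, and the same holds for $V^*$. Each matrix has $O(\log d)$ bands. So
there are bands $J$ of $V$ and $J'$ of $V^*$ with
$$b=\E\|J'(O-\bar O)J\|_2^2\ge\gamma\Var O.$$
Let $r'$ be the rank of $J'$.

{\bf Case 1:} $r'\le d^{3/2}$. The claim follows from Lemma \ref{l:small}.

{\bf Case 2:} $r'>d^{3/2}$. We have $\tr(J'V^*)\ge b$. The claim follows from
Lemma \ref{l:large}, applied to $(g^{-1},O^{\top})$ and $J'$.

Now let $g$ be uniform on the set $B$ given by Theorem \ref{t:periods} for our $\eta$. The
claim holds for every distribution on $B$. So we may apply it repeatedly to the
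conditional law of $g$ given the earlier observations, observing nothing when the
conditional variance is less than $\tau$. The mean variance $q_k$ after $k$ rounds satisfies
$q_0\le D$ and
$$q_{k+1}\le(1-\gamma/2)q_k+\gamma\tau/2.$$
After $C\log^3d$ rounds it is at most $2\tau$. By the chain rule, the total price is at most
$C\theta d^{5/2}\log^5d$.

Two conditionally independent copies $g,g'$ now satisfy $\E\|O(g)-O(g')\|_2^2\le4\tau$. So
$\|O(g)-O(g')\|\le\rho/4$ with probability at least $1/2$. By Lemma \ref{l:info}(c), there are
$g_0\in B$ and at least $\exp(-C\theta d^{5/2}\log^5d)|B|$ elements $g\in B$ with
$\|O(g)-O(g_0)\|\le\rho/4$. For these elements $g_0^{-1}g\in A^2$ and
$u(g_0^{-1}g)\approx O(g_0)^{\top}O(g)$, while $\delta(g_0^{-1}g)$ and $v(g_0^{-1}g)$ are negligible. Thus $g_0^{-1}g\in U$.
Since $|B|\ge\exp(-Cd^2\log d)|A|$, the theorem follows.
\end{proof}

\section{An extended inverse result for all groups}

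\begin{theorem}\label{t:main}
For every $\eps>0$ there is an effective constant $C_\eps$ such that the following holds.
Let $A$ be a $K$-approximate group in any group. Then there are subgroups
$H\trianglelefteq\Gamma\le\langle A\rangle$ such that:
\begin{itemize}
\item[(a)] $A$ is covered by $\exp(C_\eps(\log K)^{5/2+\eps})$ left cosets of $\Gamma$.
\item[(b)] $A^{C_\eps}$ contains $H$ and a generating set of $\Gamma$.
\item[(c)] $\Gamma/H$ has a central series with at most $C_\eps(\log K)^{13}$ factors, all of them
cyclic. At most $C_\eps\log K$ of the factors are infinite.
\end{itemize}
\end{theorem}

{\bf Example 1.} The box $[-N,N]^h\subseteq\Z^h$ is a $2^h$-approximate group. As $N\to\infty$, it cannot
be covered by boundedly many cosets of a subgroup of rank less than $h$. So the last
bound in (c) has the correct order.

\medskip

We take
$$\Gamma=\langle U\rangle,\qquad H=\{g\in U:M(g)=0\},$$
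and we write $\|g\|=\|M(g)\|$. By \eqref{e:proper}, $U$ is contained in $A^C$, so it is finite.
The proof consists of three lemmas.

\begin{lemma}\label{l:words}
Suppose that the elements $g,h,g_1,\dots,g_k$ have displacement at most $\delta_0$.
\begin{itemize}
\item[(a)] If $p=\sum\|g_i\|\le1/100$ and $w=g_1^{\pm1}\cdots g_k^{\pm1}$, then $\delta(w)\le\delta_0$ and
$$\Big\|M(w)-\sum\pm M(g_i)\Big\|\le10p^2.$$
\item[(b)] If $\|g\|,\|h\|\le1/100$, then $\delta([g,h])\le\delta_0$ and $\|[g,h]\|\le5\|g\|\|h\|$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:detect}, $\delta(g)\le\delta_0\|g\|$. So all the products below have displacement at most
$\delta_0$, and \eqref{e:quasi} applies to them.

(a) From $g_ig_i^{-1}=1$ we get $\|M(g_i^{-1})+M(g_i)\|\le3\|g_i\|^2$. By \eqref{e:quasi}, the function
$1+2\|\cdot\|$ is submultiplicative, so all partial products have norm at most $2p$. Summing
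the errors in \eqref{e:quasi} gives the result.

(b) We have $\|M(gh)-M(hg)\|\le4\|g\|\|h\|$. Since $gh=hg\,[g,h]$, the left side is at least
$(1-2\|hg\|)\,\|[g,h]\|$, and $\|hg\|\le3/100$.
\end{proof}

In particular, $H$ is a finite subgroup. Put $\Gamma_0=H$. As long as $\Gamma_{i-1}\ne\Gamma$, choose
$z_i\in U\setminus\Gamma_{i-1}$ with the least norm $r_i=\|z_i\|$, and put $\Gamma_i=\langle\Gamma_{i-1},z_i\rangle$. This ends with
$\Gamma_s=\Gamma$. We have $0<r_1\le\dots\le r_s\le\rho$, and
\begin{equation}\label{e:short}
\delta(w)\le\delta_0\ \text{ and }\ \|w\|<r_i\quad\text{imply}\quad w\in\Gamma_{i-1}.
\end{equation}

\begin{lemma}\label{l:series}
Each $\Gamma_i$ is normal in $\Gamma$, each $\Gamma_i/\Gamma_{i-1}$ is cyclic and central in $\Gamma/\Gamma_{i-1}$, and
$s\le d^{13}$.
\end{lemma}

\begin{proof}
Let $g\in U\cup U^{-1}$, so that $\|g\|\le2\rho$. By Lemma \ref{l:words}(b) and \eqref{e:short}, we have
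$[H,g]\subseteq H$ and $[z_i,g]\in\Gamma_{i-1}$. The first two assertions follow by induction.

Choose an integer $n$ with $\max(D(D+1),d)\le n\le Cd^4$, and put $t=n^2$. The matrices
$M(g)$ lie in a normed space of dimension at most $n$, and $t^2\rho\le Cd^{-4}$.

{\bf Claim 1:} $r_{i+t}>2r_i$ whenever $i+t\le s$.

Suppose not, and consider the $2^t$ products $z_i^{k_i}\cdots z_{i+t-1}^{k_{i+t-1}}$ with exponents in $\{0,1\}$.
For two of them with different exponents we have $w'w^{-1}\notin\Gamma_{i-1}$, as the last differing
exponent shows. By \eqref{e:short} and Lemma \ref{l:words}(a), the sums $\sum k_lM(z_l)$ are
at distance at least $r_i-10(4tr_i)^2\ge r_i/2$ from each other. They lie in a ball of radius
$2tr_i$. Comparing volumes gives $2^t\le(1+8t)^n$, which is false.

Keep every $4t$-th element of the sequence $z_i$, and call these elements $y_1,y_2,\dots$. By
Claim 1, $\|y_{k+1}\|\ge16\|y_k\|$. Put $\zeta_k=M(y_k)/\|y_k\|$. Let $\cK_k$ be the convex hull of
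$\pm\zeta_1,\dots,\pm\zeta_k$ and the ball of radius $1/(8n)$ about $0$.

{\bf Claim 2:} $\zeta_{k+1}\notin2n\cK_k$.

Otherwise $\zeta_{k+1}$ is within $1/4$ of a sum $\sum_{l\le k}a_l\zeta_l$ with $\sum|a_l|\le2n$. Let $r=\|y_{k+1}\|$. Round
$a_lr/\|y_l\|$ towards zero to an integer $m_l$, and put $w=y_1^{m_1}\cdots y_k^{m_k}$. By
Lemma \ref{l:words}(a),
$$\|w^{-1}y_{k+1}\|\le\frac r4+\frac r{15}+10(2n+1)^2r^2<r.$$
This contradicts \eqref{e:short} and the choice of $y_{k+1}$.

By Claim 2, the three translates of $(1-1/n)\cK_k$ by $0$ and $\pm\zeta_{k+1}/n$ are disjoint. They lie in
$\cK_{k+1}$. So at each step the volume is multiplied by at least $3(1-1/n)^n\ge1.05$. All the $\cK_k$
lie in the unit ball, whence $1.05^k\le(8n)^n$. Therefore $s\le Cn^3\log n\le d^{13}$.
\end{proof}

\begin{lemma}\label{l:hirsch}
At most $C\log K$ of the factors $\Gamma_i/\Gamma_{i-1}$ are infinite.
\end{lemma}

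\begin{proof}
Let $h_i$ be the number of infinite factors among the first $i$. Put $Q_0=\{1\}$. Put
$Q_i=Q_{i-1}\{1,z_i\}$ if the $i$-th factor is infinite, and $Q_i=Q_{i-1}$ otherwise. We show by
induction that
\begin{equation}\label{e:bm}
|XQ_iY|\ge2^{h_i}\sqrt{|X||Y|}
\end{equation}
for finite non-empty $X,Y\subseteq\Gamma_i$. This is clear for $i=0$.

Write $X=\bigcup_az_i^aX_a$ and $Y=\bigcup_bY_bz_i^b$, where $X_a,Y_b\subseteq\Gamma_{i-1}$ and $a,b$ run over
representatives of the cyclic factor. Let $p=\max|X_a|$ and $q=\max|Y_b|$. Suppose that the
factor is infinite. By induction, the cosets with indices $a+b$ and $a+b+1$ each contain
at least
$$2^{h_{i-1}}\sqrt{|X_a||Y_b|}\ge2^{h_{i-1}}\sqrt{pq}\,\min(|X_a|/p,|Y_b|/q)$$
elements of $XQ_iY$. For $0<\lambda\le1$, let $E=\{a:|X_a|\ge\lambda p\}$ and $F=\{b:|Y_b|\ge\lambda q\}$. Then
$|E+F+\{0,1\}|\ge|E|+|F|$. Integrating over $\lambda$, we get
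$$|XQ_iY|\ge2^{h_{i-1}}\sqrt{pq}\,(|X|/p+|Y|/q)\ge2^{h_i}\sqrt{|X||Y|}.$$
If the factor is finite, use the index $a+b$ alone and $|E+F|\ge(|E|+|F|)/2$. This proves
\eqref{e:bm}.

Since $s\rho\le1/100$, Lemma \ref{l:words}(a) and \eqref{e:proper} give $Q_s\subseteq A^C$. Take
$X=Y=A^2\cap\Gamma$. Then $XQ_sY$ lies in $\Gamma$ and is covered by $K^C$ left translates of $A$. Each
of these meets $\Gamma$ in at most $|A^2\cap\Gamma|$ elements. So \eqref{e:bm} gives $2^{h_s}\le K^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $j>3/\eps$, and note that $d\le C\log K$. Part (b) holds because $H\subseteq U\subseteq A^C$. Part
(c) follows from Lemmas \ref{l:series} and \ref{l:hirsch}.

For (a), choose an element $a\in A$ in each left coset of $\Gamma$ which meets $A$. The sets
$a(U\cap A^2)$ are disjoint and lie in $A^3$. By Theorem \ref{t:rot}, their number is at most
\[
K^2\exp\big(Cd^{5/2+3/j}\log^5d\big)\le\exp\big(C_\eps(\log K)^{5/2+\eps}\big).\qedhere
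\]
\end{proof}

\begin{corollary}\label{c:doubling}
Let $S$ be a finite non-empty subset of a group, with $|S^2|\le K|S|$. Then $S$ is covered by
$\exp(C_\eps(\log K)^{5/2+\eps})$ left cosets of a subgroup $\Gamma$ with the following property: $\Gamma$ has
a normal subgroup $H$ of order at most $K^{C_\eps}|S|$ for which Theorem \ref{t:main}(c) holds.
If the group is torsion-free, then $\Gamma$ is nilpotent of Hirsch length at most $C_\eps\log K$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:main} to the approximate group given by Theorem T, and enlarge $C_\eps$.
In a torsion-free group the finite subgroup $H$ is trivial.
\end{proof}

\end{document}
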